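\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\curvearrowright}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[1]{\langle #1 \rangle}

\begin{document}
\title[A sharp threshold for factors of Bernoulli shifts]{A Sharp Threshold for Principal Algebraic Actions to be Factors of Bernoulli Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the free group on $a,b$, let $f=1+a+b$, and let $X_{f}$ be the Pontryagin dual of $\Z(G)/\Z(G)f$. Lind and Schmidt asked whether $G\cc X_{f}$ is mixing, whether it has completely positive entropy for every sofic approximation, and whether it is Bernoulli. We answer yes, yes, and no. In fact, every equivariant measurable map from a Bernoulli shift to $X_{f}$ is almost surely constant. This example lies exactly at a threshold. Its convolution operator has an inverse in noncommutative $L^{p}$ for all $p<1$, and we prove that, over any countable group, a principal algebraic action is a factor of a Bernoulli shift as soon as this inverse is in $L^{1}$. Our starting point is Hayes' method of convolving independent noise with square summable inverses.
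\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a countable, discrete group $G$, and write $\T=\R/\Z$. For $f=\sum_{h}f_{h}h\in\Z(G)$ and $x$ in $\R^{G}$ or $\T^{G}$, put
\[(T_{f}x)(g)=\sum_{h\in G}f_{h}\,x(gh).\]
The compact group $X_{f}=\{x\in\T^{G}:T_{f}x=0\}$ is the Pontryagin dual of $\Z(G)/\Z(G)f$. The shift $(gx)(h)=x(g^{-1}h)$ acts on it by automorphisms, and so preserves its Haar measure $m_{X_{f}}$. This is the \emph{principal algebraic action} defined by $f$. We are interested in deciding when it is a factor of a Bernoulli shift.

For $G=\Z^{d}$, Rudolph and Schmidt \cite{RS} proved that completely positive entropy is enough. For nonamenable groups, the positive results in the literature rest on an inverse of $f$. Bowen \cite{BowenExp} convolved independent noise with an inverse in $\ell^{1}(G)$. Hayes \cite{HayesWE} saw that, for centered noise, a formal inverse in $\ell^{2}(G)$ suffices, and used this to prove weak equivalence to a Bernoulli shift. He later showed that such an inverse gives completely positive sofic entropy \cite{HayesMaxMin}, and obtained factor maps from Bernoulli shifts for lopsided elements and harmonic models under orderability and growth assumptions \cite{HayesHarm}. Lind and Schmidt \cite{LS} proved that $3-a-b$ defines a Bernoulli action of the free group on $a,b$, and Li and Liu \cite{LL} extended this to many lopsided elements.

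Lind and Schmidt end \cite{LS} with the element $1+a+b$, to which none of this applies. They ask whether its action is mixing, whether it has completely positive entropy with respect to every sofic approximation, and whether it is isomorphic to a Bernoulli shift. Our main result answers these questions.

\begin{thm}\label{T:LS}
Let $G$ be the free group on $a,b$ and let $f=1+a+b$. Then $G\cc(X_{f},m_{X_{f}})$ is mixing and has completely positive entropy with respect to every sofic approximation. It is not a factor of a Bernoulli shift. Indeed, every equivariant measurable map from a Bernoulli shift to $X_{f}$ is almost surely constant.
\end{thm}

So the Rudolph--Schmidt theorem fails for principal actions of free groups, and it fails for a polynomial whose commutative version is Bernoulli. Non-Bernoulli actions of sofic groups with completely positive entropy were constructed by Austin and Burton \cite{AB}. The closest earlier result is due to Austin, Bowen and Shriver \cite{ABS}, who found totally disconnected algebraic examples over free products of finite cyclic groups. They prove completely positive entropy along suitable sofic approximations, and they show that their actions are not weakly contained in a Bernoulli shift. That obstruction is absent here: the action in Theorem \ref{T:LS} \emph{is} weakly contained in a Bernoulli shift, by \cite[Theorem 1.2]{HayesMaxMin}.

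We deduce Theorem \ref{T:LS} from a dichotomy for a family of elements.

\begin{thm}\label{T:family}
Let $G$ be the free group on $a_{1},\dots,a_{k}$ with $k\geq2$, let $m$ be a nonzero integer, and let $f=m+a_{1}+\dots+a_{k}$.
\begin{enumerate}[(i)]
\item If $m^{2}\geq k$, then $G\cc(X_{f},m_{X_{f}})$ is a factor of a Bernoulli shift.
\item If $m^{2}<k$, then $G\cc(X_{f},m_{X_{f}})$ is mixing and has completely positive entropy with respect to every sofic approximation, but every equivariant measurable map from a Bernoulli shift to $X_{f}$ is almost surely constant.
\end{enumerate}
\end{thm}

Part (i) comes from a criterion valid for all groups. Let $\mu_{f}$ be the spectral measure of $|T_{f}|$, acting on $\ell^{2}(G)$, at the basis vector $\one_{e}$. Having an $\ell^{2}$ formal inverse amounts to $\int\lambda^{-2}\,d\mu_{f}(\lambda)<\infty$ (see \cite[Section 2]{HayesWE}). We need only half of this exponent.

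\begin{thm}\label{T:L1}
Let $G$ be a countable, discrete group and let $f\in\Z(G)$. If $\int_{[0,\infty)}\lambda^{-1}\,d\mu_{f}(\lambda)<\infty$, then $G\cc(X_{f},m_{X_{f}})$ is a factor of a Bernoulli shift.
\end{thm}

The exponent is optimal. For $f=1+a+b$ we will see that $\mu_{f}([0,\delta])\leq2\delta$, so that $\int\lambda^{-p}\,d\mu_{f}<\infty$ for every $p<1$. We do not address whether the factors in Theorem \ref{T:L1} are isomorphic to Bernoulli shifts.

The idea we take from \cite{HayesWE} is to convolve centered independent noise with square summable approximations to $f^{-1}$, and to reduce modulo $1$. In Section \ref{S:L1} we do this with random kernels, each of which inverts a part of the system $T_{f}x=0$. In Section \ref{S:CPE} we do it with sparse integer noise, and use the resulting product formula to measure how much of the noise can be recovered. When $m^{2}<k$ these convolutions diverge as the approximation improves. What they produce instead, after normalization, is a real Gaussian solution of $T_{f}\eta=0$, a \emph{Gaussian wave} as in \cite{CGHV}. In Section \ref{S:const} we use this wave as a source of noise to rule out maps from Bernoulli shifts.

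That last section owes much to Backhausz and Szegedy \cite{BS}, who combined entropy inequalities with Gaussian smoothing to show that almost eigenvectors of random regular graphs are Gaussian. We need a sharp tail estimate in the same spirit. We apply it to a tree of partially resampled inputs, a device from the study of overlap gaps \cite{GS,HS}. No single scale gives a contradiction. Rather, the $j$th scale costs variance at least of order $1/(j\log j)$, and these costs are not summable.

\section{Preliminaries on approximate inverses}\label{S:prelim}

We regard $\R(G)$ as a subspace of $\ell^{2}(G)$, so that $(T_{\alpha}x)(g)=\ip{x,g\alpha}$ and $T_{\alpha}^{*}\beta=\beta\alpha$. We abbreviate $T_{f}$ to $T$. If $B$ is a bounded operator commuting with the shift, we set $\tau(B)=\ip{B\one_{e},\one_{e}}$ and $\|B\|_{(p)}=\|B\one_{e}\|_{p}$. The latter is the $\ell^{p}$ norm of every row and column of $B$. Since $\tau$ is a trace, $\mu_{f}$ is also the spectral measure of $|T^{*}|$. For $t\in\T$, we let $|t|$ be the distance from $t$ to $0$.

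An \emph{iid field} is a family $\omega=(\omega(g))_{g\in G}$ of independent, identically distributed elements of a standard Borel space. A \emph{factor} of $\omega$ is an equivariant measurable function of $\omega$, and we speak of \emph{factor fields} and \emph{factor sets}. Every iid field is a factor of one with uniform values in $[0,1]$. For a factor field $v$ we write $\PP(v\neq0)$ for $\PP(v(e)\neq0)$, and so on. The density of a factor set $S$ is $d(S)=\PP(e\in S)$.

We write $H$, $h$ and $I$ for Shannon entropy, differential entropy and mutual information. If $z$ is discrete, then $I(z;V)$ is the average, over the events $E=\{z=z_{0}\}$, of the relative entropy of the law of $V$ given $E$ with respect to the law of $V$. By the Donsker--Varadhan inequality this relative entropy is at least
\begin{equation}\label{E:DV}
\E[\phi(V)\mid E]-\log\E\exp\phi(V)
\end{equation}
for any $\phi$ for which both terms are finite.

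For the remainder of this section, $G$ and $f$ are as in Theorem \ref{T:family}. Put $a_{0}=e$, $A=\{a_{0},\dots,a_{k}\}$, $c_{0}=m$ and $c_{1}=\dots=c_{k}=1$. For $\delta>0$ define
\[R_{\delta}=T^{*}(TT^{*}+\delta^{2})^{-1},\qquad \Gamma_{\delta}=\delta(T^{*}T+\delta^{2})^{-1},\qquad\Gamma'_{\delta}=\delta(TT^{*}+\delta^{2})^{-1}.\]
The operators $R_{\delta}$ are our approximate inverses. They satisfy $TR_{\delta}=1-\delta\Gamma_{\delta}'$ and $R_{\delta}^{*}R_{\delta}\leq\delta^{-1}\Gamma'_{\delta}$.

\begin{prop}\label{P:resolvent}
The following hold.
\begin{enumerate}[(i)]
\item We have $\tau(\Gamma_{\delta})=\tau(\Gamma'_{\delta})\leq1$ and $\mu_{f}([0,\delta])\leq2\delta$. In particular, $T$ is injective on $\ell^{2}(G)$.
\item If $m^{2}\geq k$, then $\mu_{f}([0,\delta])\leq2\delta^{4/3}$.
\item If $m^{2}<k$, then $\|R_{\delta}\|_{(4)}$, $\|\Gamma_{\delta}\|_{(4)}$ and $\|\Gamma_{\delta}'\|_{(4)}$ stay bounded as $\delta\to0$.
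\end{enumerate}
\end{prop}

\begin{proof}
Take two copies of $G$, whose elements we call \emph{variables} and \emph{equations}. Join the equation $g$ to the variable $ga_{i}$ by an edge of type $i$ and weight $c_{i}$. Since $a_{1},\dots,a_{k}$ is a free basis, this graph is a $(k+1)$-regular tree. Let $\mathcal{A}$ be its weighted adjacency operator. The blocks of $(\mathcal{A}-\mathrm{i}\delta)^{-1}$ are $\mathrm{i}\Gamma_{\delta}$, $\mathrm{i}\Gamma'_{\delta}$, $R_{\delta}$ and $R_{\delta}^{*}$. Its diagonal entries equal $\mathrm{i}\rho$, where $\rho=\tau(\Gamma_{\delta})$. If we delete an edge of type $i$, the diagonal entry at either endpoint becomes $\mathrm{i}\rho_{i}$ for some $\rho_{i}>0$. The Schur complement formula gives the usual recursions on a tree,
\[\rho^{-1}=\delta+\sum_{j}c_{j}^{2}\rho_{j},\qquad\rho_{i}^{-1}=\delta+\sum_{j\neq i}c_{j}^{2}\rho_{j}.\]
It also shows that the entry of $(\mathcal{A}-\mathrm{i}\delta)^{-1}$ between the ends of a path with types $i_{1},\dots,i_{n}$ is
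\begin{equation}\label{E:path}
\mathrm{i}\rho\prod_{l=1}^{n}(-\mathrm{i}c_{i_{l}}\rho_{i_{l}}).
\end{equation}
By symmetry $\rho_{1}=\dots=\rho_{k}$, and so
\begin{equation}\label{E:cavity}
1=\delta\rho_{0}+k\rho_{0}\rho_{1},\qquad1=\delta\rho_{1}+m^{2}\rho_{0}\rho_{1}+(k-1)\rho_{1}^{2}.
\end{equation}

(i): We have $\mu_{f}([0,\delta])\leq2\delta\rho$, and $\rho\leq\rho_{1}\leq1$ by (\ref{E:cavity}).

(ii): Here (\ref{E:cavity}) gives $\rho_{1}^{2}\leq1-k\rho_{0}\rho_{1}=\delta\rho_{0}\leq\delta/\rho_{1}$. Hence $\rho\leq\delta^{1/3}$.

(iii): Since $\rho_{0}\rho_{1}\leq1/k$, the second equation of (\ref{E:cavity}) keeps $\rho_{1}$ away from $0$ as $\delta\to0$. It follows that $\rho_{0}\rho_{1}\to1/k$ and $(k-1)\rho_{1}^{2}\to1-m^{2}/k$. So $\rho$ and all the $\rho_{i}$ have finite, positive limits. Put $\gamma_{i}=\rho/\rho_{i}$ and $w_{i}=c_{i}^{2}\rho_{i}^{2}$. The recursions say that
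\begin{equation}\label{E:gamma}
1-\gamma_{i}=\rho c_{i}^{2}\rho_{i}=w_{i}\gamma_{i},\qquad\sum_{i}(1-\gamma_{i})=1-\delta\rho.
\end{equation}
Thus $\sum_{j\neq i}w_{j}\gamma_{j}\leq\gamma_{i}$. By induction, the sum of $w_{i_{1}}\cdots w_{i_{n}}\gamma_{i_{n}}$ over the paths of length $n$ from a given vertex is at most $1$. So the squared moduli of the entries (\ref{E:path}) have uniformly bounded sums over spheres. In the limit, the $k+1\geq3$ numbers $1-\gamma_{i}$ are positive with sum $1$. Hence $\gamma_{i}+\gamma_{j}>1$, or equivalently $w_{i}w_{j}<1$, for $i\neq j$. The entries (\ref{E:path}) therefore decay exponentially in $n$, uniformly for small $\delta$. These two bounds together give (iii).
\end{proof}

When $m^{2}<k$, we reserve $\rho,\rho_{i},\gamma_{i}$ from now on for the limiting values. So $0<\gamma_{i}<1$ and $\sum_{i}\gamma_{i}=k$. By (\ref{E:path}), the matrices $\rho^{-1}\Gamma_{\delta}$ converge entrywise. The \emph{wave} is the centered Gaussian field $\eta$ on $G$ whose covariance is this limit. Its law is invariant, each $\eta(g)$ has variance $1$, and $\E\,\eta(e)\eta(g)\to0$ as $g\to\infty$. Since $0\leq T\Gamma_{\delta}T^{*}\leq\delta$, we have $T\eta=0$ almost surely. We write $\eta_{A}=(\eta(a_{0}),\dots,\eta(a_{k}))$, and likewise for other fields.

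\begin{prop}\label{P:wave}
Suppose that $m^{2}<k$. Give $\Pi=\{v\in\R^{k+1}:\sum_{i}c_{i}v_{i}=0\}$ the Euclidean norm $(\sum_{i}\gamma_{i}v_{i}^{2})^{1/2}$.
\begin{enumerate}[(i)]
\item The vector $\eta_{A}$ is a standard Gaussian in $\Pi$. Each coordinate functional on $\Pi$ has norm $1$.
\item There is a $\kappa>0$ so that $\gamma_{i}+\gamma_{j}\geq1+\kappa$ for $i\neq j$, and $\sum_{i}\gamma_{i}|v_{i}|\geq(1+\kappa)\max_{i}|v_{i}|$ for $v\in\Pi$.
\item If $\alpha\in\Z(G)\setminus\Z(G)f$, then $\E\ip{\eta,\alpha}^{2}>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i): By (\ref{E:path}) and (\ref{E:gamma}),
\[\E\,\eta(a_{i})\eta(a_{j})=\frac{1_{i=j}}{\gamma_{i}}-\rho^{2}\frac{c_{i}c_{j}}{\gamma_{i}\gamma_{j}},\qquad\sum_{i}\frac{c_{i}^{2}}{\gamma_{i}}=\rho^{-2}.\]
This is the covariance of independent Gaussians of variances $1/\gamma_{i}$, conditioned to lie in $\Pi$. The second assertion holds because $\eta(a_{i})$ has variance $1$.

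(ii): We saw above that $\gamma_{i}+\gamma_{j}>1$. If $v\in\Pi$ and $\max_{i}|v_{i}|=1$, then $\sum\gamma_{i}|v_{i}|\geq\sum\gamma_{i}v_{i}^{2}\geq1$ by (i). If the first inequality is an equality, then every $|v_{i}|$ is $0$ or $1$. At least two of them are nonzero, so the second inequality is then strict. Now use compactness.

(iii): Build a finite subtree containing the support of $\alpha$ by adding one equation at a time, along with its variables. Each new equation has exactly one old variable $g$. Covariances are multiplicative along paths, so given $\eta(g)$ the values at the new variables are independent of the old ones. By (i), their conditional law has full support among the solutions of the new equation. Hence the restriction of $\eta$ to the subtree has full support in the space of real solutions of its equations.

If $\ip{\eta,\alpha}=0$ almost surely, it follows that $\alpha=\beta f$ with $\beta\in\R(G)$. Suppose $\beta\notin\Z(G)$. Root the tree, and choose an equation $g$ with $\beta_{g}\notin\Z$ as far from the root as possible. One of the variables $ga_{1},ga_{2}$ is a child of $g$. The coefficient of $\alpha$ there is congruent to $\beta_{g}$ modulo $1$, which is absurd. So $\alpha\in\Z(G)f$.
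\end{proof}

The first of the three questions can be answered at once.

\begin{prop}\label{P:mixing}
If $m^{2}<k$, then $G\cc(X_{f},m_{X_{f}})$ is mixing.
\end{prop}

\begin{proof}
By orthogonality of characters, it suffices to show that every nonzero element of $\Z(G)/\Z(G)f$ has finite stabilizer. Let $\alpha\notin\Z(G)f$. If $g\alpha-\alpha\in\Z(G)f$, then $\E\ip{\eta,g\alpha}\ip{\eta,\alpha}=\E\ip{\eta,\alpha}^{2}>0$. The left side tends to $0$ as $g\to\infty$, so there are only finitely many such $g$.
\end{proof}

\section{Integrable Inverses}\label{S:L1}

In this section we prove Theorem \ref{T:L1}. By Proposition \ref{P:resolvent} (ii), this also proves Theorem \ref{T:family} (i). So let $G$ be arbitrary, and assume that $\int\lambda^{-1}\,d\mu_{f}<\infty$. In particular, $T$ and $T^{*}$ are injective on $\ell^{2}(G)$. We will start from a uniformly random point of $\T^{G}$ and enforce the equations in countably many rounds, much as in Babai's nearest plane algorithm \cite{Babai}. The following lemma provides the substitute for an $\ell^{2}$ formal inverse.

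\begin{lem}\label{L:triangular}
There are a partition $G=\bigsqcup_{n\geq0}D_{n}$ and vectors $(\xi_{g})_{g\in G}$ in $\ell^{2}(G,\R)$, depending equivariantly and measurably on an iid field $\omega$, so that $\E\|\xi_{e}\|_{2}^{2}<\infty$ and almost surely
\[\ip{\xi_{g},hf}=1_{g=h}\quad\mbox{whenever $g\in D_{n}$ and $h\in D_{0}\cup\dots\cup D_{n}$.}\]
\end{lem}

\begin{proof}
For $0<s\leq1$, let $\eps(s)$ be the largest $\eps$ with $\mu_{f}([0,\eps))\leq s/2$, and let $J(s)=\int_{[\eps(s),\infty)}\lambda^{-2}\,d\mu_{f}$. Then $J$ is positive, finite and nonincreasing. If $\eps(s)\leq\lambda$, then $s\leq2\mu_{f}([0,\lambda])$. So Fubini's theorem and Markov's inequality give
\begin{equation}\label{E:J}
\int_{0}^{1}J(s)\,ds\leq2\int\lambda^{-2}\mu_{f}([0,\lambda])\,d\mu_{f}(\lambda)\leq2\left(\int\lambda^{-1}\,d\mu_{f}\right)^{2}<\infty.
\end{equation}
For $S\subseteq G$, let $\mathcal{K}(S)$ be the closed span of $\{gf:g\in S\}$, and let $P_{S}$ be the projection onto it. Say that a factor set $D$ is \emph{$b$-separated over} a factor set $S$ if, almost surely, $D\cap S=\varnothing$ and
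\[\dist\big(gf,\mathcal{K}((S\cup D)\setminus\{g\})\big)^{2}\geq1/b\quad\mbox{for all $g\in D$.}\]

\emph{Claim: if $d(S)=1-s<1$ then, after adjoining an independent iid field, there is a factor set of positive density which is $5J(s)$-separated over $S$.}

The bounded equivariant random operators form a finite von Neumann algebra with trace $\tau(B)=\E\ip{B\one_{e},\one_{e}}$. As $P_{S}$ is the range projection of $T^{*}1_{S}$ and $T^{*}$ is injective, $\tau(P_{S})=d(S)$. Put $P=1-P_{S}$ and $Q=1_{G\setminus S}$, and note that $TP=QTP$. Let $B=|T|^{-2}1_{[\eps(s),\infty)}(|T|)T^{*}$. Then $BT$ is a projection of trace at least $1-s/2$, and $\tau(QB^{*}BQ)=s\|B\one_{e}\|_{2}^{2}=sJ(s)$. By Cauchy--Schwarz,
\[s/2\leq\tau(BTP)=\tau(BQ\,TP)\leq(sJ(s))^{1/2}\big(\E\|Pf\|_{2}^{2}\big)^{1/2}.\]
Since $Pf=0$ when $e\in S$, there is positive probability that $e\notin S$ and $\dist(f,\mathcal{K}(S))^{2}\geq1/(4J(s))$.

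Let $\omega'$ be an independent uniform iid field, and let $U_{\theta}=\{g:\omega'(g)\leq\theta\}$. As $\theta\downarrow0$, the projections $P_{S\cup U_{\theta}}$ decrease to a projection which dominates $P_{S}$ and has the same trace, so they decrease to $P_{S}$. Hence, for some $\theta>0$, the set
\[D'=\big\{g\notin S:\dist\big(gf,\mathcal{K}((S\cup U_{\theta})\setminus\{g\})\big)^{2}\geq1/(5J(s))\big\}\]
has positive density. The event $e\in D'$ is independent of $\omega'(e)$. So $D'\cap U_{\theta}$ has positive density, and this set proves the claim.

Now let $\omega=(\omega_{1},\omega_{2},\dots)$ consist of independent uniform iid fields, and set $S_{0}=\varnothing$. Suppose that $S_{n}$ is a factor of $\omega_{1},\dots,\omega_{n}$, and put $s_{n}=1-d(S_{n})$. If $s_{n}=0$, let all remaining sets be empty. Otherwise, among the factors of $\omega_{1},\dots,\omega_{n+1}$ which are $5J(s_{n}/2)$-separated over $S_{n}$, choose $D_{n}$ with density at least half of the supremum. Put $S_{n+1}=S_{n}\cup D_{n}$.

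Suppose that $s_{n}\to s>0$. Apply the claim to $\bigcup_{n}S_{n}$ to get a set $D$. Once $s_{n}\leq2s$, this set is $5J(s_{n}/2)$-separated over $S_{n}$. The fields other than $\omega_{1},\dots,\omega_{n}$ on which it depends can be encoded as one uniform field. So $d(D_{n})\geq d(D)/2$ for all large $n$, which is impossible for disjoint sets. Hence the $D_{n}$ partition $G$ almost surely.

For $g\in D_{n}$, let $\zeta_{g}=(1-P_{S_{n+1}\setminus\{g\}})gf$ and $\xi_{g}=\zeta_{g}/\|\zeta_{g}\|_{2}^{2}$. These vectors have the required inner products, and by (\ref{E:J})
\[\E\|\xi_{e}\|_{2}^{2}\leq\sum_{n}5J(s_{n}/2)(s_{n}-s_{n+1})\leq5\int_{0}^{1}J(s/2)\,ds<\infty.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:L1}]
By invariance, $\E\sum_{h}\xi_{h}(g)^{2}=\E\|\xi_{e}\|_{2}^{2}$. So almost surely $\sum_{h}\xi_{h}(g)^{2}<\infty$ for all $g$. Condition on $\omega$, and let $y$ be an independent Haar random point of $\T^{G}$. The endomorphism $T$ of $\T^{G}$ is onto, since its dual is injective. Thus the coordinates of $Ty$ are independent and uniform.

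By induction on $n$, define $z(g)\in[-1/2,1/2)$ for $g\in D_{n}$ by
\[z(g)\equiv(Ty)(g)-\sum_{h\in S_{n}}z(h)\ip{\xi_{h},gf}\pmod 1,\]
where $S_{n}=D_{0}\cup\dots\cup D_{n-1}$. The inductive hypothesis is that $z|_{S_{n}}$ is a function of $(Ty)|_{S_{n}}$ with independent uniform coordinates. These are centered, so the series converges in $L^{2}$. Since $(Ty)|_{D_{n}}$ is Haar distributed and independent of $(Ty)|_{S_{n}}$, the hypothesis passes to $n+1$.

Now set $x=y-\sum_{h\in G}z(h)\xi_{h}$ modulo $1$. In each coordinate the series has orthogonal terms and converges in $L^{2}$, regardless of the order of summation. So $x$ is a factor of the iid field $(\omega,y)$. For $g\in D_{n}$, Lemma \ref{L:triangular} gives
\[(Tx)(g)=(Ty)(g)-\sum_{h\in S_{n}}z(h)\ip{\xi_{h},gf}-z(g)=0\quad\mbox{in $\T$,}\]
so $x\in X_{f}$. Finally, $x-y$ depends only on $\omega$ and $Ty$. Translating $y$ by an element of $X_{f}$ therefore translates $x$ by the same element, and so the law of $x$ is $m_{X_{f}}$.
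\end{proof}

\section{Completely Positive Entropy}\label{S:CPE}

For the rest of the paper, $G$ and $f$ are as in Theorem \ref{T:family} and $m^{2}<k$. Fix a sofic approximation $\sigma_{n}\colon G\to\operatorname{Sym}(d_{n})$. As $G$ is free we may assume that each $\sigma_{n}$ is a homomorphism, since this changes each $\sigma_{n}(g)$ at only $o(d_{n})$ points.

We use two results of Hayes, and refer to \cite{HayesPinsker} for the definitions. First, $G\cc(X_{f},m_{X_{f}})$ is strongly sofic whenever $T$ is injective on $\ell^{2}(G)$ (see \cite[Theorem 1.2]{HayesMaxMin} and the discussion after it). Second, a strongly sofic algebraic action $G\cc(X,m_{X})$ has completely positive entropy provided that, for every proper, closed, invariant subgroup $Y$, the topological entropy of $X/Y$ in the presence of $X$ is positive \cite[Corollary 1.4]{HayesPinsker}.

Let $T_{\alpha}$ also act on $\R^{d_{n}}$ and $\T^{d_{n}}$, by $(T_{\alpha}\phi)(j)=\sum_{h}\alpha_{h}\phi(\sigma_{n}(h)^{-1}j)$. On both spaces put $|\phi|_{2}^{2}=d_{n}^{-1}\sum_{j}|\phi(j)|^{2}$. Let $N_{n}(\alpha,\eps,\nu)$ be the least number of $\eps$-balls needed to cover
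\[\{T_{\alpha}\phi:\phi\in\T^{d_{n}},\ |T\phi|_{2}\leq\nu\}.\]

\begin{lem}\label{L:count}
If $\alpha\in\Z(G)\setminus\Z(G)f$, then there is an $\eps>0$ with
\[\inf_{\nu>0}\liminf_{n\to\infty}d_{n}^{-1}\log N_{n}(\alpha,\eps,\nu)>0.\]
\end{lem}

\begin{proof}
Below, $c$ and $C$ are positive constants depending only on $f$ and $\alpha$. We take $\eps$ small, and then $s>0$ small in terms of $\eps$. Put
\[\delta_{1}=s\eps^{-1},\qquad\delta_{2}=s\eps^{-7/4},\qquad F=T_{\alpha}R_{\delta_{1}}.\]
We use the same letter for an operator on $\ell^{2}(G)$ and for the matrix of size $d_{n}$ given by the same formula. With the parameters fixed, each of our operators is a norm limit of $*$-polynomials in $T$ and $T_{\alpha}$, uniformly in $n$. So in all but $o(d_{n})$ rows, the diagonal entry, the $\ell^{2}$ norm and the $\ell^{4}$ norm are within $o(1)$ of their values on $\ell^{2}(G)$. In the other rows they are bounded.

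Let $z\in\{-1,0,1\}^{d_{n}}$ have independent symmetric coordinates, each nonzero with probability $s$. Let $\zeta,\zeta'$ be independent standard Gaussian vectors, independent of $z$, and set
\[W=Fz+\sqrt{s}\,\delta_{2}^{-1}\zeta.\]

\emph{Claim 1: $\liminf_{n}d_{n}^{-1}I(z;W)\geq cs\eps^{-7/4}$.}

\emph{Claim 2: for every $\nu>0$ and all large $n$, we have $I(z;W)\leq\log N_{n}(\alpha,\eps,\nu)+Cs\eps^{-3/2}d_{n}$.}

For small $\eps$, these two claims imply the lemma.

To prove Claim 1, let $B=(F^{*}F+\delta_{2}^{-2})^{-1}F^{*}$ and $K=BF$. We first show that, on $\ell^{2}(G)$,
\begin{equation}\label{E:K}
\tau(K)\geq c\delta_{2},\qquad\|K\|_{(4)}=O_{\eps}(s).
\end{equation}
Since $\delta_{1}\leq\delta_{2}$, we have
\[R_{\delta_{1}}R_{\delta_{1}}^{*}\geq T^{*}T(T^{*}T+\delta_{2}^{2})^{-1}(T^{*}T+4\delta_{2}^{2})^{-1}=\frac{2\Gamma_{2\delta_{2}}-\Gamma_{\delta_{2}}}{3\delta_{2}}.\]
Let $L=T_{\alpha}(2\Gamma_{2\delta_{2}}-\Gamma_{\delta_{2}})T_{\alpha}^{*}/(3\delta_{2})$. Then $0\leq L\leq FF^{*}$ and $\|L\|\leq C\delta_{2}^{-2}$. As $\delta\to0$ we have $\tau(T_{\alpha}\Gamma_{\delta}T_{\alpha}^{*})\to\rho\,\E\ip{\eta,\alpha}^{2}$, which is positive by Proposition \ref{P:wave} (iii). So $\tau(L)\geq c/\delta_{2}$, and by operator monotonicity
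\[\tau(K)=\tau\big(FF^{*}(FF^{*}+\delta_{2}^{-2})^{-1}\big)\geq\tau\big(L(L+\delta_{2}^{-2})^{-1}\big)\geq c\delta_{2}.\]
Next, $0\leq K\leq\delta_{2}^{2}F^{*}F\leq K'$, where $K'=\|T_{\alpha}\|^{2}\delta_{2}^{2}\delta_{1}^{-1}\Gamma'_{\delta_{1}}$. By the Schur product theorem, the entrywise squares satisfy $0\leq K\circ K\leq K'\circ K'$. Hence
\[\|K\|_{(4)}^{4}=\tau((K\circ K)^{2})\leq\tau((K'\circ K')^{2})=\|K'\|_{(4)}^{4},\]
and Proposition \ref{P:resolvent} (iii) completes the proof of (\ref{E:K}).

Let $\Theta=BW=Kz+\sqrt{s}\,\delta_{2}^{-1}B\zeta$. As in \cite[Lemma 3.1]{HayesWE}, independence gives a product formula:
\[\E\exp(\pm\Theta(j)/s)=\exp\left(\frac{(BB^{*})_{jj}}{2s\delta_{2}^{2}}\right)\prod_{l}\big(1+s(\cosh(K_{jl}/s)-1)\big).\]
For all but $o(d_{n})$ indices $j$ we have $\sum_{l}(K_{jl}/s)^{4}=O_{\eps}(1)$. Since $K^{2}+\delta_{2}^{-2}BB^{*}=K$, the logarithm of the right side is then at most $K_{jj}/(2s)+O_{\eps}(s)$. Also $\E[\Theta(j)\mid z(j)]=K_{jj}z(j)$. Applying (\ref{E:DV}) to the events $z(j)=\pm1$, we get
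\[I(z(j);\Theta(j))\geq K_{jj}/2-O_{\eps}(s^{2}).\]
The coordinates of $z$ are independent, so $I(z;W)\geq\sum_{j}I(z(j);\Theta(j))$. Claim 1 now follows from (\ref{E:K}).

We turn to Claim 2. Let $\delta<\delta_{1}$, and let $\phi$ be $R_{\delta}z$ modulo $1$. As $z$ is integral, $T\phi\equiv-\delta\Gamma'_{\delta}z$, and so $\limsup_{n}\E|T\phi|_{2}^{2}\leq\delta$. Fix $\delta$ so small that $\PP(|T\phi|_{2}>\nu)\leq\eps^{2}$ for large $n$. Let $Y$ be the center nearest to $T_{\alpha}\phi$ in an optimal cover. Then
\[H(Y)\leq\log N_{n}(\alpha,\eps,\nu),\qquad\E|Y-T_{\alpha}\phi|_{2}^{2}\leq2\eps^{2}.\]
To pass from $R_{\delta}$ to $R_{\delta_{1}}$, we reveal in addition
\[Y'=(R_{\delta}-R_{\delta_{1}})z+\eps\Gamma_{\delta_{1}}^{1/2}\zeta'.\]
The covariances of the two summands are functions of $|T|$. At $\lambda$, the first is at most $s\delta_{1}^{4}\lambda^{-2}(\lambda^{2}+\delta_{1}^{2})^{-2}$ and the second is $\eps^{2}\delta_{1}(\lambda^{2}+\delta_{1}^{2})^{-1}$. Their ratio is a continuous function bounded by $s\delta_{1}\eps^{-2}\lambda^{-2}$. Gaussians maximize entropy for a given covariance, so Proposition \ref{P:resolvent} (i) gives
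\[\limsup_{n}\frac{I(z;Y')}{d_{n}}\leq\frac12\int\log\Big(1+\frac{s\delta_{1}}{\eps^{2}\lambda^{2}}\Big)d\mu_{f}\leq\int_{0}^{\infty}\log\Big(1+\frac{s^{2}}{\eps^{3}\lambda^{2}}\Big)d\lambda=\pi s\eps^{-3/2}.\]

Define $U=\frac{1}{2\pi}\sin(2\pi(Y-T_{\alpha}Y'))$ coordinatewise. Modulo $1$, the vector $Y-T_{\alpha}Y'$ differs from $Fz$ by an error of mean square at most $C\eps^{2}$. Moreover $|\frac{1}{2\pi}\sin(2\pi t)-t|\leq\pi t^{2}$, and
\[\limsup_{n}\frac{1}{d_{n}}\sum_{j}\E(Fz)(j)^{4}\leq3s^{2}\|F\|_{(2)}^{4}+s\|F\|_{(4)}^{4}\leq C(s/\delta_{1})^{2}+Cs\leq C\eps^{2}.\]
Thus $\E|U-Fz|_{2}^{2}\leq C\eps^{2}$ for large $n$. Using Gaussian maximality once more,
\[I(z;W\mid Y,Y')\leq h(W-U)-h(\sqrt{s}\,\delta_{2}^{-1}\zeta)\leq C\eps^{2}\delta_{2}^{2}s^{-1}d_{n}=Cs\eps^{-3/2}d_{n}.\]
Since $I(z;W)\leq H(Y)+I(z;Y')+I(z;W\mid Y,Y')$, this proves Claim 2.
\end{proof}

\begin{thm}\label{T:CPE}
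If $m^{2}<k$, then $G\cc(X_{f},m_{X_{f}})$ has completely positive entropy with respect to every sofic approximation.
\end{thm}

\begin{proof}
Let $Y\neq X_{f}$ be a closed, invariant subgroup, and choose $\alpha\in\Z(G)\setminus\Z(G)f$ annihilating $Y$. Given $\phi\in\T^{d_{n}}$, put $x_{j}(g)=\phi(\sigma_{n}(g)^{-1}j)$. The map $j\mapsto x_{j}\in\T^{G}$ is equivariant, and $\ip{x_{j},\alpha}=(T_{\alpha}\phi)(j)$. If $|T\phi|_{2}\leq\nu$ then, by compactness, most of the $x_{j}$ are close to $X_{f}$. Moving them into $X_{f}$ gives a microstate, with errors which tend to $0$ with $\nu$ uniformly in $n$. The function $\ip{\cdot,\alpha}$ is continuous on $X_{f}/Y$, so Lemma \ref{L:count} shows that $X_{f}/Y$ has positive topological entropy in the presence of $X_{f}$. The two results quoted above finish the proof.
\end{proof}

\section{Maps from Bernoulli Shifts}\label{S:const}

It remains to show that every $X_{f}$-valued factor field is constant. Our plan is to resample a little of the input, lift the change in the output to a real field $u$, and study the sparse integer field $Tu$. We need two facts about such fields. Large values must be accompanied by many more values of moderate size (Lemma \ref{L:expansion}). On the other hand, the tails are subgaussian outside an event whose probability is comparable to $\PP(Tu\neq0)$ (Lemma \ref{L:tail}). In this section, constants depend only on $f$.

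Both facts come from the next inequality. Its proof is the splitting argument behind Bowen's $f$-invariant \cite{BowenF}.

\begin{lem}\label{L:info}
Let $\omega$ be an iid field and $w$ a real random field, and suppose that the law of $(\omega,w)$ is invariant. Then $I(\omega;w_{A})\geq kI(\omega;w(e))$.
\end{lem}

\begin{proof}
By taking a supremum over finite partitions of the base, we may assume that $\omega$ is finite valued. For finite $B\subseteq G$ let
\[\Delta(B)=H(\omega_{AB}\mid w_{A})-kH(\omega_{B}\mid w(e)).\]
By subadditivity and invariance, $\Delta(\{e\})\leq H(\omega(e))$. Suppose that $a_{j}g\in AB$ for some $j$. Then
\[H(\omega_{Ag}\mid\omega_{AB},w_{A})\leq\sum_{i\neq j}H(\omega(a_{i}g)\mid\omega_{a_{i}B},w(a_{i}))=kH(\omega(g)\mid\omega_{B},w(e)),\]
which says that $\Delta(B\cup\{g\})\leq\Delta(B)$. The elements $a_{j}^{-1}a_{i}$ include the generators and their inverses, so $G$ is an increasing union of finite sets $B$ with $\Delta(B)\leq H(\omega(e))$. The bipartite graph joining each $g\in B$ to each $a_{i}g\in AB$ is a forest with $(k+1)|B|$ edges. Hence $|AB|\geq k|B|+1$, and
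\[I(\omega_{AB};w_{A})-kI(\omega_{B};w(e))=(|AB|-k|B|)H(\omega(e))-\Delta(B)\geq0.\]
Now let $B$ increase to $G$.
\end{proof}

Put $L=|m|+k$.

\begin{lem}\label{L:expansion}
There is a $q_{0}>0$ with the following properties.
\begin{enumerate}[(i)]
\item If $v$ is a real factor field with $\PP(v\neq0)\leq q_{0}$, then $\PP(v\neq0)\leq2\PP(Tv\neq0)$.
\item If $y$ is a $\T$-valued factor field, $s>0$, and $4\PP(Ty\neq0)\leq\PP(|y|>s)\leq q_{0}$, then
\[\PP(|y|>s/L)\geq\Big(1+\frac{1}{4(k+1)}\Big)\PP(|y|>s).\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be a factor set of density $q>0$. Put $N=|S\cap A|$ and $q'=\PP(N\geq1)$, so that $q\leq q'\leq(k+1)q$. Lemma \ref{L:info} with $w=1_{S}$ gives
\[kq\log(1/q)\leq H(w_{A})\leq q'\log(1/q)+O(q).\]
So $q'\geq(k-1/4)q$ if $q\leq q_{0}$ and $q_{0}$ is small. Then $\E[N;N\geq2]\leq2(\E N-q')\leq5q/2$. Since $0<m^{2}<k$, at least three indices $i$ have $|c_{i}|=1$. Therefore, with probability at least $q/2$, we have $S\cap A=\{a_{i}\}$ for one of these indices.

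Taking $S=\{v\neq0\}$ gives (i). For (ii), take $S=\{|y|>s\}$. With probability at least $q/4$, the event above occurs and $(Ty)(e)=0$. In that case $s<\sum_{j\neq i}|c_{j}||y(a_{j})|$, so $s/L<|y(a_{j})|\leq s$ for some $j$. A union bound over $j$ gives (ii).
\end{proof}

We now bring in the wave. We use the entropic form of the geometric Brascamp--Lieb inequality \cite{CCE}. It says that if $u_{i}$ are unit vectors in a Euclidean space, and $\gamma_{i}>0$ satisfy $\sum_{i}\gamma_{i}\ip{u_{i},x}^{2}=\|x\|^{2}$ for all $x$, then $h(W)\leq\sum_{i}\gamma_{i}h(\ip{u_{i},W})$ for every random vector $W$ with finite entropy and finite second moment. By Proposition \ref{P:wave} (i), this applies to the coordinate functionals on $\Pi$.

\begin{lem}\label{L:BL}
Let $v$ be a bounded real factor field such that $Z=(Tv)(e)$ is finite valued, and let $V=v_{A}$. Let $E$ be an event determined by $V$, of probability $q>0$. Suppose that $\phi\colon\R\to\R$ is bounded and Borel, that $\E\exp\phi(v(e))\leq3$, and that $\sum_{i}\gamma_{i}\phi(V_{i})\geq b$ on $E$. Then
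\[b\leq\log(1/q)+H(Z)/q+1+k\log3.\]
\end{lem}

\begin{proof}
Let $\eta$ be an independent wave, let $t>0$, and put $W=V+t\eta_{A}$. The numbers $I(V;W_{i})=I(V_{i};W_{i})$ are finite and equal. Since $\sum_{i}\gamma_{i}=k$, Lemma \ref{L:info} for $w=v+t\eta$ gives
\[\sum_{i}\gamma_{i}I(V;W_{i})\leq I(V;W).\]
Let $\chi=(Z,1_{E})$. Given $\chi$, the vector $W$ has a density on a translate of $\Pi$. So $h(W\mid\chi)\leq\sum_{i}\gamma_{i}h(W_{i}\mid\chi)$. For the Gaussian $t\eta_{A}$ the same inequality is an equality, and subtracting the two gives $I(V;W\mid\chi)\leq\sum_{i}\gamma_{i}I(V;W_{i}\mid\chi)$. As $\chi$ is a function of $V$,
\[I(V;W)\leq H(\chi)+I(V;W\mid\chi)\leq H(\chi)+\sum_{i}\gamma_{i}\big(I(V;W_{i})-I(\chi;W_{i})\big).\]
Comparing the two displays, we see that $\sum_{i}\gamma_{i}I(\chi;W_{i})\leq H(\chi)$. Let $t\to0$. By lower semicontinuity of mutual information,
\[\sum_{i}\gamma_{i}I(1_{E};V_{i})\leq H(Z)+q\log(1/q)+q.\]
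By (\ref{E:DV}), the left side is at least $q(b-k\log3)$.
\end{proof}

\begin{lem}\label{L:tail}
There are $\eps_{0},p_{0},C_{0}>0$ with the following property. Let $v$ and $Z$ be as in Lemma \ref{L:BL}, let $0<p\leq p_{0}$, and let $\sigma>0$. If
\[\PP(Z\neq0)\leq p,\qquad H(Z)\leq p\log(1/p),\qquad\PP(|v|>\sigma)\leq\eps_{0},\]
then $\PP\big(|v|>C_{0}\sigma\sqrt{\log(1/p)}\big)\leq C_{0}p$.
\end{lem}

\begin{proof}
Rescaling $v$, we may assume that $\sigma=\eps_{0}$. Put $r=p\log(1/p)$, which is at least $2p$ if $p_{0}$ is small. Let $Q(s)=\PP(|v|>s)$ and $\varphi(s)=s^{2}+s$, and set
\[N(s)=\E\exp\varphi(\min(|v(e)|,s))=1+\int_{0}^{s}\varphi'(x)\exp(\varphi(x))Q(x)\,dx.\]

Suppose that $N(s)\leq3$ and $Q(s)\geq2r$. The event $E=\{Z=0,\ |V_{0}|>s\}$ has probability at least $Q(s)/2\geq r$. On $E$ the vector $V'=sV/\max_{i}|V_{i}|$ lies in $\Pi$, and $|V'_{i}|\leq\min(|V_{i}|,s)$. So Proposition \ref{P:wave} (i) and (ii) give
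\[\sum_{i}\gamma_{i}\varphi(\min(|V_{i}|,s))\geq s^{2}+(1+\kappa)s=\varphi(s)+\kappa s.\]
By Lemma \ref{L:BL}, there is a constant $C_{1}$ depending only on $k$ with
\begin{equation}\label{E:boot}
\exp(\varphi(s))Q(s)\leq C_{1}\exp(-\kappa s).
\end{equation}
Choose $s_{0}$ with $\int_{s_{0}}^{\infty}C_{1}\varphi'(x)\exp(-\kappa x)\,dx<1$. Then choose $\eps_{0}$ with $\exp\varphi(\eps_{0})+\eps_{0}\exp\varphi(s_{0})\leq2$, so that $N(s_{0})\leq2$.

We claim that $N(s)<3$ whenever $Q(s)\geq2r$. If not, there is a first $s_{1}\in(s_{0},s]$ with $N(s_{1})=3$. Then (\ref{E:boot}) holds on $[s_{0},s_{1}]$, and integrating it gives $N(s_{1})<3$, a contradiction. Now let $\theta=\sqrt{\log(2/r)}\leq\sqrt{\log(1/p)}$. Since $N(\theta)\geq2Q(\theta)/r$, the claim forces $Q(\theta)<2r$.

It remains to remove the logarithm in $r$. We use Lemma \ref{L:BL} again, with $\phi(x)=\log(1/r)1_{|x|>\theta}$ and $E=\{Z=0,\ |V_{0}|>k\theta\}$. We have just shown that $\E\exp\phi(v(e))\leq3$. On $E$ some $|V_{j}|$ with $j\geq1$ exceeds $\theta$, so we may take $b=(1+\kappa)\log(1/r)$. If $q=\PP(E)\geq p$ and $p_{0}$ is small, then
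\[\frac{p\log(1/p)}{q}\geq(1+\kappa)\log(1/r)-\log(1/p)-1-k\log3\geq\frac{\kappa}{2}\log(1/p).\]
So in any case $q\leq(1+2/\kappa)p$, and $Q(k\theta)\leq(2+2/\kappa)p$.
\end{proof}

If $Z$ is integer valued and $\E|Z|\leq p$ with $p$ small, then comparison with the weights $p^{|n|}$ gives
\begin{equation}\label{E:intent}
H(Z)\leq p\log\frac1p+\log\frac{1+p}{1-p}\leq2p\log\frac{1}{2p}.
\end{equation}
So Lemma \ref{L:tail} applies to such a $Z$, with $2p$ in place of $p$.

\begin{thm}\label{T:const}
If $m^{2}<k$, then every equivariant measurable map $\Phi$ from a Bernoulli shift to $X_{f}$ is almost surely constant.
\end{thm}

\begin{proof}
To \emph{run an iid field for time $t$} is to resample each coordinate independently with probability $1-\exp(-t)$. This is a reversible Markov process. We call $(\omega,\omega')$ a \emph{$t$-pair} if it has the joint law of the field at times $0$ and $t$. For such a pair, put $y_{t}=\Phi(\omega)-\Phi(\omega')$. Approximating $\Phi(\omega)(e)$ by functions of finitely many coordinates, we see that $\E|y_{t}(e)|\to0$ as $t\to0$.

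A \emph{lift at time $t$} is a bounded real field $u$, which is a factor of a $t$-pair together with an independent iid field, and which satisfies
\[u\equiv y_{t}\pmod1,\qquad\PP(|u|\geq1/2)\leq q_{0}.\]
We may allow $u$ to be a factor of any iid field having the $t$-pair as two of its components, since the other components can be sampled site by site. The field $Tu$ is integer valued. We call $w(u)=\E|(Tu)(e)|$ the \emph{weight} of $u$, and we let $p(t)$ be the infimum of the weights of lifts at time $t$.

\emph{Step 1: basic properties of lifts.} Let $u^{0}_{t}$ be the representative of $y_{t}$ with values in $[-1/2,1/2)$. It is a lift for small $t$, and $p(t)\leq w(u^{0}_{t})\to0$. Any lift $u$ agrees with $u_{t}^{0}$ wherever $|u|<1/2$. So Lemma \ref{L:expansion} (i) gives $\PP(u\neq u_{t}^{0})\leq2w(u)+2w(u_{t}^{0})$. Let $\eps_{1}=\min(\eps_{0},q_{0})/10$. It follows that there are $t_{0},w_{0}>0$ so that, for $t\leq t_{0}$, we have $p(t)\leq w_{0}/2$ and
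\begin{equation}\label{E:small}
\PP(|u|>1/10)\leq\eps_{1}\quad\mbox{for every lift $u$ at time $t$ with $w(u)\leq w_{0}$.}
\end{equation}
Insert a midpoint into a $2t$-pair, and add nearly optimal lifts for the two halves. By (\ref{E:small}) the sum is a lift, so
\begin{equation}\label{E:doubling}
p(2t)\leq2p(t)\quad\mbox{for $t\leq t_{0}$.}
\end{equation}

\emph{Step 2: if $p(t)=0$ for some $0<t\leq t_{0}$, then $\Phi$ is constant.} For large $n$, choose lifts $u_{n}$ at time $t$ with $w(u_{n})\leq2^{-n}$. The field $u_{n}-u_{n+1}$ is integer valued, so (\ref{E:small}) and Lemma \ref{L:expansion} (i) give $\PP(u_{n}\neq u_{n+1})=O(2^{-n})$. Thus the $u_{n}$ stabilize at each site to a factor field $u\equiv y_{t}$ with $Tu=0$. By Lemma \ref{L:tail}, we have $\PP(|u|>C_{0}\sqrt{n})=O(2^{-n})$, and so $u(e)\in L^{2}$. Its mean is zero, since $m+k\neq0$. On functions of mean zero the Koopman representation of a Bernoulli shift embeds in a multiple of the regular representation, where $f$ acts injectively by Proposition \ref{P:resolvent} (i). Hence $u=0$, and $\Phi(\omega)=\Phi(\omega')$ almost surely. For any bounded real $F$ we have $\operatorname{Cov}(F(\omega),F(\omega'))\leq\exp(-t)\operatorname{Var}F(\omega)$. Taking $F$ to be a function of $\Phi$ shows that $\Phi$ is constant.

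We now assume that $p(t)>0$ for all $0<t\leq t_{0}$, and derive a contradiction.

\emph{Step 3: choice of scales.} We define times $t_{j}\downarrow0$, writing $p_{j}=p(t_{j})$ and $\ell_{j}=\log(1/p_{j})$. Take $t_{1}\leq t_{0}$ with $p_{1}$ small. Let $t_{j+1}$ be the largest of $t_{j}/2,t_{j}/4,\dots$ at which $p$ is at most $p_{j}\ell_{j}^{-4}$. By (\ref{E:doubling}),
\[\tfrac12p_{j}\ell_{j}^{-4}\leq p_{j+1}\leq p_{j}\ell_{j}^{-4}.\]
So $\ell_{j+1}\leq\ell_{j}+4\log\ell_{j}+\log2$. This gives $\ell_{j}=O(j\log j)$, and hence
\begin{equation}\label{E:diverge}
\sum_{j}1/\ell_{j}=\infty.
\end{equation}
Fix a lift $u_{j}$ at time $t_{j}$ with $w(u_{j})\leq2p_{j}$, and put $M_{j}=C_{0}\sqrt{\ell_{j}}$. By Lemma \ref{L:tail} and (\ref{E:small}), we have $\PP(|u_{j}|>M_{j})=O(p_{j})$. Let
\[\psi_{j}=\E\big[u_{j}(e)^{2};\,|u_{j}(e)|\leq M_{j}\big]\in[0,C_{0}^{2}\ell_{j}].\]
We will find a $c>0$ so that $\psi_{j}-\psi_{j+1}\geq c/\ell_{j}$ for all large $j$. By (\ref{E:diverge}), this is impossible for a nonnegative sequence.

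\emph{Step 4: averaging out the next scale.} Fix a large $j$, and let $K=\lceil\ell_{j}^{3}\rceil$. Run one iid field for time $(t_{j}-t_{j+1})/2$ in two independent ways. Then run each result for time $t_{j+1}/2$ in $K$ independent ways. This produces two groups of fields, $\omega^{1},\dots,\omega^{K}$ and $\omega^{K+1},\dots,\omega^{2K}$. Distinct members of one group form a $t_{j+1}$-pair, and members of different groups form a $t_{j}$-pair. Let $u^{r,r'}$ be the result of applying $u_{j+1}$ or $u_{j}$, as appropriate, to $(\omega^{r},\omega^{r'})$ and an independent iid field. Let $u^{r,r}=0$ and $u=u^{1,K+1}$. Put
\[b^{r}=\begin{cases}u^{r,1}+u,&r\leq K,\\ u^{r,K+1},&r>K,\end{cases}\qquad v=\frac1K\sum_{r\leq K}b^{r}-\frac1K\sum_{r>K}b^{r}.\]

Each $b^{r}-b^{r'}-u^{r,r'}$ is an integer valued signed sum of at most five lifts of weight at most $2p_{j}$. By (\ref{E:small}) it is nonzero with probability at most $5\eps_{1}\leq q_{0}$. Lemma \ref{L:expansion} (i) improves this to $20p_{j}$. Let $\Omega$ be the event that, at the site $e$, all of these sums vanish and each $|u^{r,r'}|$ is at most its truncation level $M_{j}$ or $M_{j+1}$. Then $\PP(\Omega^{c})=O(K^{2}p_{j})$. We have the identity
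\[K^{2}v^{2}=\sum_{r\leq K<r'}(b^{r}-b^{r'})^{2}-\frac12\sum_{r,r'\leq K}(b^{r}-b^{r'})^{2}-\frac12\sum_{r,r'>K}(b^{r}-b^{r'})^{2}.\]
Integrating it over $\Omega$ gives
\begin{equation}\label{E:variance}
\E[v(e)^{2};\Omega]\leq\psi_{j}-\Big(1-\frac1K\Big)\psi_{j+1}+M_{j+1}^{2}\PP(\Omega^{c})=\psi_{j}-\psi_{j+1}+O(\ell_{j}^{-2}).
\end{equation}

Write $v=u+v'$. Then $Kv'$ is a signed sum of at most $2K$ copies of $u_{j+1}$. Since $Kp_{j+1}=O(p_{j}/\ell_{j})$, we get
\begin{equation}\label{E:vprime}
\PP(Tv'\neq0)=o(p_{j}),\qquad\E|(Tv')(e)|=o(p_{j}).
\end{equation}
The variable $(Tv)(e)$ is finite valued, and is nonzero with probability $O(p_{j})$. By (\ref{E:intent}) and subadditivity, its entropy is $O(p_{j}\ell_{j}+Kp_{j+1}\ell_{j+1})=O(p_{j}\ell_{j})$.

\emph{Step 5: $\liminf_{j}\ell_{j}\E[v(e)^{2};\Omega]>0$.} Suppose not, and pass to a subsequence along which this quantity tends to $0$. By Chebyshev's inequality there are $\sigma_{j}=o(\ell_{j}^{-1/2})$ with $\PP(|v|>\sigma_{j})\leq\eps_{0}$. Apply Lemma \ref{L:tail} with $p$ a constant multiple of $p_{j}$. We obtain a constant $C_{2}$ so that, for each fixed $s>0$,
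\begin{equation}\label{E:upper}
\PP(|v|>s)\leq C_{2}p_{j}\quad\mbox{for all large $j$.}
\end{equation}

Let $[v]$ be the field of nearest integers to $v$, and let $y$ be $v$ modulo $1$. Thus $|y|=|v-[v]|\leq|v|$. By (\ref{E:small}) and (\ref{E:upper}), the field $u-[v]$ is a lift at time $t_{j}$ for large $j$. So $\E|T(u-[v])(e)|\geq p_{j}$. Now
\[T(u-[v])=T(v-[v])-Tv',\qquad|T(v-[v])|\leq L/2.\]
By (\ref{E:vprime}), it follows that $T(v-[v])(e)$ is a nonzero integer with probability at least $p_{j}/L$ for large $j$. On this event some $|y(a_{i})|$ is at least $1/L$. Therefore
\[\PP\Big(|y|>\frac{1}{2L}\Big)\geq\frac{p_{j}}{(k+1)L}.\]
Since $Ty\equiv Tv'$, we have $\PP(Ty\neq0)=o(p_{j})$. In view of (\ref{E:upper}), we may apply Lemma \ref{L:expansion} (ii) any fixed number $n$ of times once $j$ is large. This gives
\[\Big(1+\frac{1}{4(k+1)}\Big)^{n}\frac{p_{j}}{(k+1)L}\leq\PP\Big(|y|>\frac{1}{2L^{n+1}}\Big)\leq C_{2}p_{j},\]
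which is false for large $n$. This proves Step 5.

Step 5 and (\ref{E:variance}) give the inequality announced in Step 3, and with it the contradiction.
\end{proof}

Proposition \ref{P:mixing} and Theorems \ref{T:CPE} and \ref{T:const} together prove Theorem \ref{T:family} (ii). Theorem \ref{T:LS} is the case $k=2$, $m=1$. Indeed, $X_{f}$ then contains the constant $1/3$, so its Haar measure is not a point mass and cannot be the image of a Bernoulli measure under an equivariant map.

\end{document}
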